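# Defect Nucleation up to the Benjamin–Feir Line in the Two-Dimensional Complex Ginzburg–Landau Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the phase diagram of the two-dimensional complex Ginzburg–Landau equation, a band of defect-free phase turbulence borders the Benjamin–Feir line. We prove that everywhere on the unstable side of this line, the band included, arbitrarily small perturbations of the uniform oscillation can produce topological defects. Small random perturbations produce a positive density of defects in large systems. The threshold for defect formation from the uniform oscillation in the thermodynamic limit is therefore exactly the Benjamin–Feir line.

Chaté and Manneville [1] charted the regimes of the two-dimensional complex Ginzburg–Landau equation (CGL) by simulation. They found phase turbulence, in which the field has no zeros, between the Benjamin–Feir line BF and a second line L. They left open whether L merges with BF in infinitely large systems.

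Here we treat this question analytically, for solutions that start near the uniform oscillation. The result covers all parameters with a saturating nonlinearity.

## 1. Introduction to the problem

The equation of [1] is $\partial_tA=A+(1+ib_1)\nabla^2A-(b_3-i)|A|^2A$, with $b_3>0$. Rescaling $A$ gives

$$\partial_tA=A+(1+ib)\nabla^2A-(1+ic)|A|^2A,\qquad b=b_1,\quad c=-1/b_3. \tag{1}$$

The uniform oscillation $e^{-ict}$ is unstable when $b_1>b_3$, that is, when $1+bc<0$. In two dimensions, data with $|A|\le2$ give global solutions with $|A|\le K(b,c)$ [8].

Simulations have been read both ways. Manneville and Chaté argued that phase turbulence breaks down in the thermodynamic limit [2]. In one dimension the nature of the transition has been disputed [3], and Brusch et al. conjectured that a defect-free band survives [4]; see the review [5].

The closest rigorous results are one-dimensional upper bounds. Van Baalen justified phase dynamics on a ring whose length is limited by the distance to BF [6]. Li et al. bounded the growth of solutions of the Kuramoto–Sivashinsky phase equation by a power of $\log t$ [7]. Neither result decides the question.

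We say that $A$ has a *defect* in a disc if $A\neq0$ on the boundary circle and has nonzero winding number along it. This property survives uniformly small changes of $A$.

**Theorem 1.** *Let $b_1>b_3>0$, $0<\delta<1$ and $k\ge2$. For every sufficiently large $T$ there exist $f\in C_c^\infty(\mathbb R^2)$ with $\|f\|_{C^k}<\delta$, and numbers $r_0,\delta'>0$, with the following property. Every solution of (1) with $|A(\cdot,0)|\le2$ and*

$$|A(\mathbf x,0)-1-f(\mathbf x)|\le\delta'\quad\text{for }|\mathbf x|\le r_0$$

*has a defect within $|\mathbf x|\le r_0$ at time $T$.*

Next take a periodic square of integer side $L$ and random data $1+f$. Assume that the restrictions of $f$ to the unit cells are independent, with a common law whose support is the ball of radius $\delta<1$ in $C([0,1]^2;\mathbb C)$. Such data have no zeros and no net winding.

**Theorem 2.** *(a) Let $b_1>b_3>0$. However small $\delta$ is, for every sufficiently large $T$ there is $c_T>0$ such that, for large $L$, the solution has at least $c_TL^2$ defects at time $T$ with probability at least $1-e^{-c_TL^2}$.*

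*(b) Let $b_1<b_3$, $b_3>0$. If $\delta\le\delta_0(b_1,b_3)$, the solution never vanishes, whatever $L$.*

Part (b) is a diffusive stability statement of a familiar kind [16], included to show that the threshold is sharp. Until Section 5 we assume $1+bc<0$, so that $b>0>c$.

The proof uses the second dimension through an exact symmetry. If $A(y,t)$ solves (1), then so does

$$\sqrt\rho\;e^{i\kappa x-ib\kappa^2t}A(\sqrt\rho\,y,\rho t),\qquad \kappa=\sqrt{1-\rho}. \tag{2}$$

Applied to weak rolls, periodic in $y$, this gives a family $P_\rho$. The state $P_1$ is close to the uniform oscillation. For small $\rho$ the field is weak, and interfering waves create defects (Section 2). The modulation equations of the rolls are elliptic (Section 3). This lets a solution pass from $P_1$ to small $\rho$ in finitely many steps, each on a much smaller scale than the one before (Section 4).

Several ideas are borrowed. Khanin, Khmelev and Sobolevskii obtained unbounded gradients from a cascade of scales in an externally forced Hamilton–Jacobi equation [9]. Duchon and Robert used algebras of measures for an elliptic evolution problem [10]. High-order approximate unstable solutions follow Grenier [11], and the division by Cauchy integrals is in the manner of Ehrenpreis [12]. For the validity of modulation equations with analytic data on a single scale, see [13].

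## 2. Histories, waves and defects

### 2.1 Histories

Let ${\rm Res}\,A$ be the left side of (1) minus the right side, and let $\|f\|_*=\sup e^{-|\mathbf x|}|f|$. The kernel of $e^{t(1+ib)\nabla^2}$ has Gaussian modulus. Gronwall's lemma therefore gives $\Lambda>0$ such that, for fields bounded by $K$,

$$\|A_1-A_2\|_*(t)\le Ce^{\Lambda(t-t_0)}\|A_1-A_2\|_*(t_0)+C\int_{t_0}^te^{\Lambda(t-t')}\|{\rm Res}\,A_1-{\rm Res}\,A_2\|_*\,dt'. \tag{3}$$

Fix $M=2\Lambda+2$ and the cone $\mathcal K=\{t\le0,\ |\mathbf x|\le M|t|\}$. A *history* with constant $C\ge1$ is a field $B$ such that

$$|B|\le2,\qquad|\nabla B|\le C,\qquad|{\rm Res}\,B|\le Ce^{Mt/2}\qquad\text{in }\mathcal K\cap\{t\le-C\}.$$

**Lemma 1.** *Let $A^T$ be any solution which at time $-T$ is bounded by $2$ and equals $B$ on $|\mathbf x|\le MT-1$. As $T\to\infty$, $A^T$ converges locally uniformly to a limit $A_B$. This limit depends on $B$ only up to terms $O(e^{Mt/2})$ in $\mathcal K$. If histories $B_j$ with a common constant converge locally uniformly to $B$, then $A_{B_j}\to A_B$ locally uniformly.*

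*Proof.* Cut $B$ off in the layer $M|t|-1\le|\mathbf x|\le M|t|$. The result $\tilde B$ has $\|{\rm Res}\,\tilde B\|_*=O(e^{Mt/2})$. By (3), $\|A^{T'}-\tilde B\|_*(-T)=O(e^{-MT/2})$ for $T'\ge T$. A second use of (3) gives $\|A^{T'}-A^T\|_*(t)=O(e^{\Lambda t-T})$, uniformly over histories with the same constant. All the assertions follow from this bound and from (3) at fixed $T$. ∎

We call $B$ *nucleating* if $A_B$ has a defect at some time. In Lemma 1, if $B$ is nucleating, so is $B_j$ for large $j$.

Write $z=(t,x,y)$. A *frequency* is a vector $\zeta=(\sigma,\xi,\eta)\in\mathbb C^3$, and $s={\rm Re}\,\sigma$ is its *rate*. We have $|e^{\zeta\cdot z}|\le e^{st/2}$ in $\mathcal K$ whenever

$$|{\rm Re}\,\xi|+|{\rm Re}\,\eta|\le s/(2M). \tag{4}$$

Condition (4) is preserved by sums. Terms satisfying it with $s\ge M$ may be left in the residual of a history.

### 2.2 Plane waves

Put $A=\sqrt\rho\,e^{i\kappa x-i(b\kappa^2+c\rho)t}(1+w)$. Then

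$$w_t=(1+ib)(\nabla^2+2i\kappa\partial_x)w-\rho(1+ic)(w+\bar w+w^2+2|w|^2+|w|^2w). \tag{5}$$

For $\zeta=(\sigma,i\mathbf p)$ define

$$Q=p_x^2+p_y^2,\quad h=\kappa p_x,\quad X=bQ+c\rho,\quad Y=Q+\rho,\quad\gamma^2=(1+c^2)\rho^2.$$

The linearized system for $(w,\bar w)$ has determinant

$$D(\zeta)=(\sigma+Y+2ibh)^2-(2h+iX)^2-\gamma^2,$$

a polynomial in $\zeta$ with real coefficients. We use the root

$$\sigma(\mathbf p)=S-Y-2ibh,\qquad S=\sqrt{\gamma^2+(2h+iX)^2},\quad {\rm Re}\,S>0.$$

Its null vector is $(1,V)$, with $V=-\rho(1-ic)/(S-2h-iX)$. For real $\mathbf p$, the instability condition ${\rm Re}\,S>Y$ reads

$$4h^2\,\frac{X^2+Y^2}{Y^2}>X^2+Y^2-\gamma^2=(1+b^2)\,Q\,(Q-\rho q_*^2),\qquad q_*^2=-\frac{2(1+bc)}{1+b^2}. \tag{6}$$

Write $\zeta(\mathbf p)=(\sigma(\mathbf p),i\mathbf p)$. Call a closed polydisc of complex wave vectors *admissible to order $N$* if:

- $\sigma$ and $V$ are holomorphic on it, (4) holds, and $Ns>M$;
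- $D\ne0$ at every sum of between $2$ and $N$ frequencies $\zeta(\mathbf p_j)$ or $\overline{\zeta(\mathbf p_j)}$ taken from it.

A *seed* is a complex measure $\mu$ on such a polydisc. Starting from

$$w_1=\int e^{\zeta\cdot z}d\mu+\overline{\int Ve^{\zeta\cdot z}d\mu},$$

solve (5) order by order in $\mu$ up to order $N$, inverting the linear system at each sum frequency. This gives a history. By Lemma 1, raising $N$, when admissible, does not change $A_B$.

The kernels obtained are holomorphic in each $\mathbf p_j$ or $\bar{\mathbf p}_j$. The history therefore depends only on the action of $\mu$ on holomorphic functions. A *point seed* acts as a finite combination of derivatives at one point. By Cauchy's formula it can be carried by an arbitrarily small torus around that point.

We use the following form of Runge's pole shifting:

(R) *If a nucleating seed is supported in the interior of an admissible polydisc, there is a nucleating point seed at its centre.*

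To see this, move $\mu$ to the distinguished boundary by Cauchy's formula, and expand the Cauchy kernel about the centre. The partial sums are point seeds and converge in total variation, so Lemma 1 applies.

### 2.3 Defects from a weak wave

**Lemma 2.** *There are $\rho_0\in(0,1)$ and $p>0$ such that the plane wave with $\rho=\rho_0$ has a nucleating point seed at $(0,p)$. Moreover $\sigma=\sigma(0,p)$ lies in $(0,1)$, and*

$$D\big(n\sigma,\,0,\,i(lp+j\sqrt{\rho_0}\,q_*)\big)\ne0 \tag{7}$$

*for all integers $n\ge1$, $l$, $j$, except when $n=|l|=1$ and $j=0$.*

*Proof. Step 1: three interfering waves.* At $\rho=0$ and $\mathbf p=(-1,0)$ we have $\sigma=1+ib$ and $V=0$. At $\rho=0$, every root of $D$ with real wave vector has rate at most $1$. Hence a fixed small polydisc around $(-1,0)$ is admissible, to a fixed order, for all small $\rho\ge0$.

Choose linearly independent real vectors $\mathbf p_1,\mathbf p_2$ close to its centre, and let $\mu$ have unit mass at each. The history is $O(\sqrt\rho)$, with residual $O(\rho^{3/2}e^{Mt})$, on the whole half-space $t\le0$. By (3), on bounded sets,

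$$A_B(\mathbf x,0)=\sqrt\rho\,e^{i\kappa x}\left(1+e^{i\mathbf p_1\cdot\mathbf x}+e^{i\mathbf p_2\cdot\mathbf x}+O(\rho)\right).$$

The leading term has a nondegenerate zero where $\mathbf p_1\cdot\mathbf x=-\mathbf p_2\cdot\mathbf x=2\pi/3$. So the seed nucleates for a small value $\rho=\rho_0$, which we fix. By (R), there are nucleating point seeds at all points near $(-1,0)$.

*Step 2: an unstable path.* Let $0<p_0^2<\rho q_*^2$. Go along the axis from $(-1,0)$ to $(-p_0,0)$, then along a circle to $(0,p_0)$. Condition (6) holds on the whole path if $\rho_0$ was taken small enough:

- On the circle, its right side is negative.
- On the axis with $Q\le2\rho$, its right side is at most $(1+b^2)Q^2<4\kappa^2Q=4h^2$.
- On the axis with $2\rho\le Q\le1$, we have $Y^2\le9Q/4<4h^2$.

Fix $N$ with $Ns>M$ on the path. Let $O\subset\mathbb C^2$ be a thin connected neighbourhood of the path. Each point of $O$ is the centre of an admissible polydisc, unless it lies in the closed set $Z$ where

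$$D(m\zeta+n\bar\zeta)=0\quad\text{for some }m,n\ge0\text{ with }2\le m+n\le N.$$

*Step 3: $Z$ does not disconnect $O$.* On the path, a sum with $m=n$ has the form $(s',0,0)$ with $s'>0$, and there $D=s'(s'+2\rho)\ne0$. For thin $O$ we may thus assume $m\neq n$. Then $(\zeta,\bar\zeta)$ lies on the variety in $\mathbb C^6$ defined by

$$D(\zeta)=D(\zeta')=D(m\zeta+n\zeta')=D(n\zeta+m\zeta')=0.$$

Its dimension is at most that of the common zero set of the leading parts, with $\sigma$ and $\sigma'$ given weight two. The leading part of $D$ is $\prod_\pm(\sigma+(1\pm ib)Q)$. Eliminating $\sigma$ and $\sigma'$ leaves, for each choice of $d_1,\dots,d_4\in\{1\pm ib\}$, two quadratic forms on $\mathbb C^4$:

$$d_3(m\mathbf p+n\mathbf p')^2-md_1\mathbf p^2-nd_2\mathbf p'^2,\qquad d_4(n\mathbf p+m\mathbf p')^2-nd_1\mathbf p^2-md_2\mathbf p'^2.$$

A nonzero form of this type is either irreducible or a multiple of $(\lambda\mathbf p+\lambda'\mathbf p')^2$. In the second case each linear factor determines $\lambda:\lambda'$. So a common factor would make the two forms proportional.

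If $mn=0$, they are nonzero multiples of $\mathbf p^2$ and $\mathbf p'^2$, and are not proportional. If $mn\ne0$, proportionality would give

$$|m^2-n^2|=|md_1/d_3-nd_1/d_4|<m+n,$$

which is impossible for $m\ne n$. The variety thus has complex dimension at most two. Its real points, and hence $Z$, have real dimension at most two. Therefore $O\setminus Z$ is connected.

By (R), the points carrying a nucleating point seed form an open and closed subset of $O\setminus Z$. By Step 1, this subset is all of $O\setminus Z$.

*Step 4: choice of $p$.* Each expression in (7) is analytic in $p$ near $p_0$. Suppose one vanishes identically, and continue the identity to large real $p$. For $h=0$ and large $Q$, both roots of $D$ have real part $-Q-\rho$. Hence $l\neq0$ and

$$n(p^2+\rho)=(lp+j\sqrt\rho\,q_*)^2+\rho,$$

which forces $n=|l|=1$ and $j=0$. So (7) holds for all but countably many $p$ near $p_0$. It implies $(0,p)\notin Z$. Finally, $\sigma(0,p)$ is real, positive and $O(\rho_0)$. ∎

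## 3. Rolls

### 3.1 Bifurcation

Periodic patterns bifurcating from the uniform oscillation are well known [4, 14]. We need the direction of the bifurcation for all $(b,c)$.

Look for $A=e^{-i\omega t}U(\theta)$, with $\theta=qy$ and $U=re^{w}$, where $w$ is even, $2\pi$-periodic and of mean zero. On even functions modulo constant phase shifts, a simple eigenvalue crosses zero transversally at $q=q_*$. The Crandall–Rabinowitz theorem [15] gives a smooth branch with amplitude $\varepsilon$. A half-period shift shows that $q,r,\omega$ are even in $\varepsilon$.

Set $\tau=(c-b)/(1+bc)>0$, $\beta=1+i\tau$ and $\ell=q^2/(q_*r)^2=1+\ell_2\varepsilon^2+\cdots$. The equation becomes

$$\ell\,(w''+w'^2)+\tfrac12\beta e^{2{\rm Re}\,w}=\text{const}.$$

Insert $w=\varepsilon\beta\cos\theta+\varepsilon^2w_2\cos2\theta+\cdots$. The coefficient of $\varepsilon^2\cos2\theta$ gives

$$w_2=\beta\left(\frac{\tau^2}{24}-\frac{i\tau}8\right),\qquad{\rm Re}\,w_2=\frac{\tau^2}6.$$

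The real part of the coefficient of $\varepsilon^3\cos\theta$ gives

$$\ell_2=2{\rm Re}(\beta w_2)+{\rm Re}\,w_2+\tfrac12=\tfrac12+\tfrac34\tau^2-\tfrac1{12}\tau^4.$$

Multiplying (1) by $\bar A$ and averaging over a period gives

$$\langle|U|^2\rangle=q^2\langle|U'|^2\rangle+\langle|U|^4\rangle,\qquad(\omega-c)\langle|U|^2\rangle=(b-c)q^2\langle|U'|^2\rangle.$$

With $J=\frac12q_*^2(1+\tau^2)$, the first identity yields $r^2=1-(3+J)\varepsilon^2+O(\varepsilon^4)$. Consequently

$$\frac{q^2}{q_*^2}=1-\left[\frac{(\tau^2-\frac92)^2}{12}+\frac{13}{16}+J\right]\varepsilon^2+O(\varepsilon^4),\qquad\omega=c+(b-c)J\varepsilon^2+O(\varepsilon^4). \tag{8}$$

The bracket is always positive, so $dq/d\varepsilon\neq0$ for small $\varepsilon>0$. By the exchange of stability theorem [15], the critical even eigenvalue is asymptotic to a nonzero multiple of $\varepsilon\,dq/d\varepsilon$. Of the three eigenvalues that vanish at $\varepsilon=0$, only two remain zero. **Zero is thus a semisimple double eigenvalue**, with eigenfunctions $iU$ and $U'$.

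### 3.2 Long waves

Consider $A=e^{i\phi(z)}U(\theta(z),z)$, and let $g\in\mathbb R^6$ collect the space-time gradients of $\phi$ and $\theta$. Then ${\rm Res}\,A=e^{i\phi}\mathcal F(g,U)$, where

$$\mathcal F=\mathcal D_tU-U-(1+ib)(\mathcal D_x^2+\mathcal D_y^2)U+(1+ic)|U|^2U,\qquad\mathcal D_j=\partial_j+i\phi_j+\theta_j\partial_\theta.$$

This is a polynomial in $(g,U)$ and their derivatives. We regard profiles as $\mathbb R^2$-valued periodic functions of $\theta$, with $U\in H^{k+2}$ and $\mathcal F\in H^k$, and we complexify these spaces.

The rolls and the symmetry (2) give $z$-independent solutions $P_\rho$ of $\mathcal F=0$, with profile $U_\rho=\sqrt\rho\,U$, for $\rho_0\le\rho\le1$. For a perturbation $u=(g,W)$, separate the linear and nonlinear parts:

$$\mathcal F(P_\rho+u)=\mathcal F'u+\mathcal N(u).$$

At frequency $\zeta$, with $g=(\phi\zeta,\theta\zeta)$ for two scalars $\phi,\theta$,

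$$\mathcal F'u=\mathcal L_\rho(\zeta)\,(W+\phi\,iU_\rho+\theta\,U_\rho').$$

Here $\mathcal L_\rho(\zeta):H^{k+2}\to H^k$ is the Bloch operator of the roll, which is Fredholm of index zero. When it is invertible, $\mathcal F'u=f$ has a unique solution with $W$ orthogonal in $L^2$ to $iU$ and $U'$. We denote this solution by $u=\mathcal R_\rho(\zeta)f$.

Semisimplicity has two consequences. First, the implicit function theorem shows that the $z$-independent solutions near $P_\rho$, normalized by this orthogonality, are parametrized by the four spatial components of $g$. Second, for small $\zeta$ we can eliminate $W$ from $\mathcal F'u=f$:

$$\left(\sigma-\xi\mathsf W_x-\eta\mathsf W_y+O(|\zeta|^2)\right)\binom\phi\theta=O(\|f\|),\qquad\|W\|\le C(\|f\|+|g|). \tag{9}$$

The matrix $\mathsf W_y$ is the Jacobian $\partial(\phi_t,\theta_t)/\partial(\phi_y,\theta_y)$ of the four-parameter family, and similarly for $\mathsf W_x$. Indeed, both are obtained by projecting $\mathcal F'(g,0)$, with $g$ constant, onto the kernel.

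We compute $\mathsf W_y$ at $\rho=1$. Under reflection in $y$, $\phi_t$ is even in $\phi_y$ and $\theta_t$ is odd, so the diagonal entries vanish. By (8), $\partial\phi_t/\partial\theta_y=-d\omega/dq>0$.

For the last entry, differentiate the equation for $w$ with respect to $\phi_y$. This shows that $(\partial\theta_t/\partial\phi_y)w'-2iq(1+ib)w'$ lies in the range of the linearized operator on odd functions. Zero is a simple eigenvalue there, also at $\varepsilon=0$, so the solvability condition is continuous in $\varepsilon$. In the limit, $w'/\varepsilon\to-\beta\sin\theta$, and the range within the mode $\sin\theta$ is $i(1+ib)\mathbb R$. Hence

$$\frac{\partial\theta_t}{\partial\phi_y}\longrightarrow\frac{2q_*{\rm Re}(i\beta)}{{\rm Re}\,[\beta/(1+ib)]}=-\frac{2q_*\tau(1+b^2)}{1+b\tau}<0.$$

For small $\varepsilon$, the eigenvalues of $\mathsf W_y$ are therefore $\pm iv$, with $v>0$. By (2), for general $\rho$,

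$$\det(\sigma-\eta\mathsf W_y)=\sigma^2+\rho v^2\eta^2. \tag{10}$$

This is the ellipticity we need.

### 3.3 Short waves

Let $\mathsf M(\sigma)$ be the $4\times4$ monodromy matrix in $y$ of the linearization about $P_1$, with $\xi=0$. Put

$$F(\sigma,\eta)=\det\big(\mathsf M(\sigma)-e^{2\pi\eta/q}\big),\qquad F_\rho(\sigma,\eta)=F(\sigma/\rho,\eta/\sqrt\rho).$$

These functions are entire. By (2), $\mathcal L_\rho(\sigma,0,\eta)$ is invertible exactly when $F_\rho\ne0$.

At $\varepsilon=0$ and $\sigma=(1+ib)R$, with $R$ large, the spatial exponents have real parts close to $\pm\sqrt R$ and $\pm\sqrt{R/(1+b^2)}$. These are distinct, so for small $\varepsilon$ the discriminant of $\mathsf M(\sigma)$ is not identically zero. The singular points of the curve $F=0$ are therefore locally finite.

### 3.4 Choice of the roll

From now on, perturbations are compactly supported measures $u=(g,W)$ in $\zeta$, of finite total variation. They represent the functions $\hat u(z)=\int e^{\zeta\cdot z}du$. We require symmetry under conjugation, so that $\hat u$ is real. Away from $\zeta=0$ we require both rows of $g$ to be parallel to $\zeta$, so that $\hat g$ consists of gradients. Products become convolutions, and derivatives in $z$ become bounded multipliers.

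A *modulation* of $P_\rho$ is such a measure whose support satisfies (4) and $s>0$, and for which

$$\|\mathcal F(P_\rho+\hat u)\|_{H^k}=O(e^{Mt/2})\quad\text{in }\mathcal K.$$

Once the constants of integration in $\phi$ and $\theta$ are chosen, it defines a history.

Take the seed of Lemma 2, with the least $N$ such that $N\sigma>M$. At $\varepsilon=0$, the operator $\mathcal L_{\rho_0}$ splits into Fourier modes in $\theta$. By (7), $\sigma$ is then a simple Bloch eigenvalue, and $\mathcal L_{\rho_0}$ is invertible at the sums of order $2,\dots,N$. Both properties persist on a small polydisc for small $\varepsilon$. The eigenvalue at $(0,p)$ stays real, by reflection symmetry and simplicity.

The recursion of Section 2.2, with $g=0$, now gives histories with a common constant, which converge as $\varepsilon\to0$ to that of Lemma 2. By Lemma 1, for small $\varepsilon$:

(N) *$P_{\rho_0}$ has a nucleating modulation carried by an arbitrarily small neighbourhood of the points $(n\sigma,0,ilp)$, $1\le n\le N$, $|l|\le n$. Here $\sigma>0$ and $N\sigma<M+1$.*

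We fix $\varepsilon>0$ so small that everything in this section holds, $|U|\le3/2$, and $\|U-1\|_{C^k}$ is a small fraction of $\delta$.

## 4. Transitions

### 4.1 Frequency domains

To change $\rho$ we need a set of frequencies, closed under addition, on which $\mathcal F'$ has a bounded right inverse. The set will contain zeros of $F_\rho$. We avoid dividing by them by writing each exponential as an average of others, without leaving the set.

Let $\bar\alpha=2/\rho_0$. Define

$$\mathfrak n(\eta)^2=16M^2\bar\alpha\,({\rm Re}\,\eta)^2+a_1^2({\rm Im}\,\eta)^2,$$

$$G^0=\{(\sigma,\eta):\ 0\le s\le M+2,\ \ |{\rm Im}\,\sigma|\le a_2s,\ \ \mathfrak n(\eta)\le s/2\}.$$

Choose $a_1>0$ and $0<a_2\le\frac12$ so small that the points in (N) project into the interior of $G^0$, and that

$$\mathfrak n\big(i\sigma/(v\sqrt{\rho_0})\big)\le s/4\quad\text{whenever }|{\rm Im}\,\sigma|\le a_2s. \tag{11}$$

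**Lemma 3.** *There are $d_0>0$, a partition $\rho_0<\rho_1<\dots<\rho_n=1$, and compact sets $\Gamma_1\subset\dots\subset\Gamma_n\subset\mathbb C^3$ with the following properties.*

*(i) Each $\Gamma_j$ satisfies (4), is invariant under conjugation, and contains $\{(\sigma,\eta)\in G^0,\ |\xi|\le d_0s\}$. It contains every sum of its elements whose rate is at most $M+2$.*

*(ii) For $\zeta\in\Gamma_j$ with $0<s\le M+1$, there is a probability measure $\nu_\zeta$ on $\Gamma_j$, weakly continuous in $\zeta$, such that*

$$\int e^{\zeta'\cdot z}\,d\nu_\zeta(\zeta')=e^{\zeta\cdot z}.$$

*There are constants $s_1,C>0$ such that, on its support, $\min(s,s_1)\le s'\le Cs$ and $\|\mathcal R_\rho(\zeta')\|\le C$ for all $\rho\in[\rho_{j-1},\rho_j]$.*

*Proof.* We work first in the variables $(\sigma,\eta)$, and add $\xi$ in the last step.

*Step 1: low rates.* By (11), the zeros of (10) stay away from the ellipse $\mathfrak n(\eta)=s/2$. By (9), there is a small $a>0$ such that $\mathcal R_\rho$ is uniformly bounded on these ellipses in $G^0$ for $0<s\le2a$ and all $\rho$. The bound persists when $|\xi|/s$ is small. For a point of $G^0$ with $s\le2a$, we use the harmonic measure of the ellipse, keeping $\sigma$ fixed.

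*Step 2: a set closed under addition.* For $1\le\alpha\le\bar\alpha$ put

$$\mathfrak m_\alpha=\sqrt{\alpha^2\,{\rm Re}(\sigma^2)-\alpha\,\mathfrak n(\eta)^2},$$

on the cone where $s\ge0$ and the radicand is nonnegative. This is a Lorentzian length, so it is superadditive. Also, $\mathfrak m_\alpha/\alpha$ is nondecreasing in $\alpha$. On this cone $|{\rm Re}\,\eta|\le s/(4M)$, and on $G^0$ we have $\mathfrak m_\alpha\ge s/2$.

Within the cone, define

$$G^+=\{s\le M+2,\ \ \mathfrak m_\alpha+\lambda|F_\rho|\ge a\},\qquad G(\rho,\alpha)=G^0\cup G^+.$$

All these sets lie in one ball, on which $F_\rho$ is bounded and Lipschitz in $(\rho,\sigma,\eta)$. Take $\lambda>0$ so small that $\lambda|F_\rho|\le a/2$ there. Then $\mathfrak m_\alpha\ge a/2$ on $G^+$. Hence $\mathfrak m_\alpha(\zeta')\ge|\zeta'|/C$ on $G$, with $C$ independent of $\lambda$.

Adding $\zeta'\in G$ to a point of $G^+$ raises $\mathfrak m_\alpha$ by at least $|\zeta'|/C$, and changes $\lambda|F_\rho|$ by $O(\lambda|\zeta'|)$. For small $\lambda$ the sum lies in $G^+$, provided its rate is at most $M+2$. Since $G^0$ is a truncated convex cone, $G$ has the closure property in (i).

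The sets are also monotone. If $\alpha'/\alpha\ge\rho'/\rho\ge1$, then $\mathfrak m_{\alpha'}-\mathfrak m_\alpha\ge\frac a2(\rho'-\rho)$ on $G^+$. For small $\lambda$ this gives

$$G(\rho,\alpha)\subset G(\rho',\alpha'). \tag{12}$$

*Step 3: avoiding tangencies.* Call $(\rho,\alpha)$ *regular* if the curve $F_\rho=0$ is smooth and transverse to $\mathfrak m_\alpha=a$ at all common points with $s\le M+2$.

On the part of $F=0$ where ${\rm Re}\,\sigma>|{\rm Im}\,\sigma|$, the equation $\mathfrak m_r=a$ defines a smooth positive function $r$. Consider the compact part where $r\le\bar\alpha$ and $s\le(M+2)/\rho_0$. Let $\mathcal B$ be the set of values of $r$ at its singular and critical points. By Section 3.3 and Sard's theorem, $\mathcal B$ is compact and has measure zero. Since

$$\mathfrak m_\alpha(\sigma,\eta)=\mathfrak m_{\alpha\rho}(\sigma/\rho,\eta/\sqrt\rho),$$

the pair $(\rho,\alpha)$ is regular whenever $\alpha\rho\notin\mathcal B$.

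Cover $\log\mathcal B$ by finitely many disjoint open intervals of total length less than $\log2$. Start at $(\rho,\alpha)=(\rho_0,1)$ and increase $\rho$ to $1$, keeping $\alpha/\rho$ constant. Whenever $\log(\alpha\rho)$ starts in or reaches one of these intervals, raise $\alpha$ to jump across it. We obtain finitely many closed segments of regular pairs, with $\alpha\le\bar\alpha$. By (12), $G$ increases along this path.

*Step 4: higher rates.* Fix a regular pair and a point $\zeta_*\in G^+$ with $s\le M+1$. There are three cases.

- If $F_\rho(\zeta_*)\ne0$, use Dirac masses near $\zeta_*$.
- If $F_\rho(\zeta_*)=0$ and $\mathfrak m_\alpha(\zeta_*)>a$, take a small circle about $\zeta_*$ in the variable $\eta$, on which $F_\rho\ne0$.
- If $F_\rho(\zeta_*)=0$ and $\mathfrak m_\alpha(\zeta_*)=a$, take a circle about $\zeta_*$, of small radius $\varrho$, in the complex line tangent to $\mathfrak m_\alpha=a$. By regularity this line is transverse to $F_\rho=0$. On the circle,
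$$\mathfrak m_\alpha+\lambda|F_\rho|\ge a-C\varrho^2+\lambda\varrho/C>a.$$

In the last two cases the circle lies in the interior of $G^+$ and avoids the zeros of $F_\rho$. So do its small translates. For points near $\zeta_*$ we use the uniform measure on the translated circle.

Finitely many such neighbourhoods cover $G^+\cap\{s\le M+1\}$. Points of $G\setminus G^+$ have $s<2a$ and are handled by Step 1. A partition of unity combines these measures.

The measures of this step lie in a compact set where $F_\rho\neq0$, so they also serve for nearby values of $\rho$. By compactness, the segments of Step 3 can be divided into finitely many intervals, each served by the set $G$ attached to one of its points. This gives the partition and increasing sets $G_j$.

*Step 5: the variable $\xi$.* Put $s_1=a/(4\bar\alpha)$. Rates on $G^+$ are at least $2s_1$, so we may assume that all rates in Step 4 exceed $s_1$. Define

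$$d(s)=\begin{cases}d_0s,&s\le s_1,\\ d_0s_1e^{s/s_1-1},&s\ge s_1,\end{cases}\qquad\Gamma_j=\{(\sigma,\eta)\in G_j,\ |\xi|\le d(s)\}.$$

The function $d$ is convex and vanishes at zero, so it is superadditive. This proves (i) for small $d_0$.

On the ellipses of Step 1, keep $\xi$ fixed. On the circles of Step 4, set $\xi'=\xi e^{(\sigma'-\sigma)/s_1}$. This preserves the bound $|\xi'|\le d(s')$. It also preserves the mean value identity, since $\xi'$ is holomorphic in $\sigma'$. For small $d_0$, invertibility at $\xi'=0$ and compactness bound $\mathcal R_\rho$ on the lifted supports. The bounds on $s'$ hold by construction. ∎

By averaging, we may assume that $\nu_\zeta$ respects conjugation. Fix $\Gamma=\Gamma_j$. Let $\chi(s)$ be continuous, equal to $1$ for $s\le M$ and to $0$ for $s\ge M+1$. If $\chi f$ is carried by $\Gamma\setminus\{0\}$, define

$$Ef=\mathcal R_\rho\int\chi(s)\,\nu_\zeta\,df(\zeta),\qquad\text{so that}\qquad\widehat{\mathcal F'Ef}=\widehat{\chi f}. \tag{13}$$

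The operator $E$ is bounded in each norm $\|f\|_R=\int(1+Rs)\,d|f|$, uniformly in $R\ge0$ and $\rho\in[\rho_{j-1},\rho_j]$. These norms are submultiplicative. Both $E$ and convolution with measures on $\Gamma$ preserve a support condition $s\ge s_*$, when $s_*\le s_1$.

### 4.2 Change of the carrier wave

**Lemma 4.** *If $P_{\rho'}$ has a nucleating modulation carried by $\Gamma_j$ for one $\rho'\in[\rho_{j-1},\rho_j]$, then so does $P_\rho$ for every $\rho$ in this interval.*

*Proof.* All bounds below are uniform on the interval, so it suffices to treat small $\Pi=P_{\rho'}-P_\rho$. We also regard $\Pi$ as a mass at $\zeta=0$. Its profile component is a real multiple of $U$, hence orthogonal to $iU$ and $U'$. For a measure $u$, let $[u]\in\mathbb R^4$ denote the spatial gradients in $\hat u(0)$.

*Step 1: a slow passage from $P_\rho$ to $P_{\rho'}$.* Take $(\xi,\eta)=i\mathbf e/R$, with $\mathbf e=(0,1)$ or $(e_0,1)$. Here $e_0>0$ is small and fixed, and $R$ is large. By (9) and (10), $\mathcal F'$ has a null mode with

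$$\sigma=\big(v\sqrt\rho+O(e_0)+O(1/R)\big)/R.$$

Its frequency belongs to $\Gamma$, by (11) and Lemma 3(i).

Normalize the mode so that $|g|=1$. Its vector $(\phi,\theta)$ is nearly an eigenvector of $\mathsf W_y$, so its real and imaginary parts are independent. Real combinations of the mode and its conjugate therefore give every value of $[u]$ in $\mathbb R^2\otimes\mathbf e$. The two directions together give all of $\mathbb R^4$. We obtain a linear map $I_R$ from $\mathbb R^4$ to null modes, uniformly bounded in $\|\cdot\|_R$, with $[I_R\mathbf a]=\mathbf a$.

Solve

$$u^{\rm s}=I_R\big[\Pi+E\mathcal N(u^{\rm s})\big]-E\mathcal N(u^{\rm s}). \tag{14}$$

Since $\mathcal N$ is at least quadratic, this is a contraction on a ball of radius $C\|\Pi\|$ in $\|\cdot\|_R$. The smallness required of $\Pi$ is independent of $R$. The solution is carried by $\Gamma\cap\{s\ge1/(CR)\}$ and satisfies $[u^{\rm s}]=[\Pi]$. By (13), its residual is the transform of $(1-\chi)\mathcal N(u^{\rm s})$.

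The weighted bound gives $\int|\zeta|\,d|u^{\rm s}|=O(1/R)$. At $z=0$, the residual and the derivatives of $\hat u^{\rm s}$ are thus $O(1/R)$. So $P_\rho+\hat u^{\rm s}(0)$ solves the $z$-independent equation up to $O(1/R)$. It has the same spatial gradients and the same normalization as $P_{\rho'}$. The implicit function theorem of Section 3.2 gives $\hat u^{\rm s}(0)\to\Pi$.

It follows that $u^{\rm s}\to\Pi$ *weakly* as $R\to\infty$. By this we mean that the total variations are bounded, and that integrals of continuous scalar functions converge in norm. Approximation by partitions of unity shows that such convergence is preserved by convolution and by continuous operator-valued multipliers. For the same reason it is preserved by $E$ on $\{s\ge s_*\}$, for any $s_*>0$.

*Step 2: carrying the given modulation along.* Let $u'$ be the nucleating modulation of $P_{\rho'}$. It is carried by $s\ge s_*$ for some $s_*\in(0,s_1]$. A delay in time by $T$ multiplies it by $e^{-\sigma T}$ and preserves nucleation. We may therefore assume that its total variation is small. Solve

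$$u^{\rm f}=u'+E\big(\mathcal N(\Pi+u')-\mathcal N(\Pi)\big)-E\big(\mathcal N(u^{\rm s}+u^{\rm f})-\mathcal N(u^{\rm s})\big). \tag{15}$$

This is a contraction in total variation on a small ball of measures carried by $\Gamma\cap\{s\ge s_*\}$, uniformly in $R$. If $u^{\rm s}$ is replaced by $\Pi$, the fixed point is $u'$. Each Picard iterate converges weakly as $R\to\infty$, and the iterates approach the fixed point uniformly in $R$. Hence $u^{\rm f}\to u'$ weakly.

Put $u=u^{\rm s}+u^{\rm f}$. We have $\mathcal F'\Pi+\mathcal N(\Pi)=0$. Together with (13)–(15), this shows that $\mathcal F(P_\rho+\hat u)-\mathcal F(P_{\rho'}+\hat u')$ is the transform of

$$(1-\chi)\big(\mathcal N(u)-\mathcal N(\Pi+u')+\mathcal N(\Pi)\big).$$

This measure is uniformly bounded, and its support satisfies (4) and $s\ge M$. So $u$ is a modulation of $P_\rho$. As $u$ is also uniformly small, the corresponding histories have a constant independent of $R$.

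Choose their phases at $z=0$ to agree with those of the history of $u'$. Since $P_\rho+\hat u\to P_{\rho'}+\hat u'$ locally uniformly, the histories converge to that of $u'$. By Lemma 1, they nucleate for large $R$. ∎

### 4.3 From the uniform oscillation to defects

*Proof of Theorem 1.* By (N) and Lemma 3(i), $P_{\rho_0}$ has a nucleating modulation carried by $\Gamma_1$. The sets $\Gamma_j$ increase, so repeated use of Lemma 4 gives a nucleating modulation of $P_1$. Let $B$ be its history, and let $A_B$ have a defect at time $t_*$.

The rates of this modulation have a positive lower bound. As $t\to-\infty$, $B$ therefore approaches a translated and phase-shifted copy of $e^{-i\omega t}U(qy)$, in $C^k$ on the sections of $\mathcal K$.

At time $t_*-T$, multiply $B$ by a constant phase so that it is close to $1$. Cut off its difference from $1$ in the outer unit layer of the section of $\mathcal K$. For all large $T$ this gives a compactly supported $f$ with $\|f\|_{C^k}<\delta$. By Lemma 1, the solution starting from $1+f$ has a defect after time $T$.

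By (3), this remains true under initial changes that are small in $\|\cdot\|_*$. We may thus smooth $f$, and then choose $\delta'$ and $e^{-r_0}$ small. ∎

*Proof of Theorem 2(a).* Place a number of order $L^2$ of disjoint blocks of unit cells in the system, each containing a disc of radius $r_0$. In each block, independently, the data are within $\delta'$ of the translate of $1+f$ with a fixed positive probability. By Theorem 1, each such block contains a defect at time $T$, whatever the data elsewhere. The binomial tail bound gives the result. ∎

## 5. Discussion

### 5.1 The stable side

*Proof of Theorem 2(b).* Let $1+bc>0$. Write $A=e^{-ict}e^{u+i\phi}$, $\psi=\phi-cu$ and $w=(u,\psi)$. Then

$$u_t=-2u+(1-bc)\nabla^2u-b\nabla^2\psi+O(u^2+|\nabla w|^2),$$

$$\psi_t=(1+bc)\nabla^2\psi+b(1+c^2)\nabla^2u+\mathcal Q(\nabla w),$$

where $\mathcal Q$ is a quadratic form.

The linear symbol has trace $-2-2Q$ and determinant $(1+b^2)Q^2+2(1+bc)Q$, so it is stable for $Q>0$. Its slow eigenvalue is $-(1+bc)Q+O(Q^2)$, and the $u$-component of the slow eigenvector is $O(Q)$. The usual splitting into low and high frequencies gives, for solutions of the linear system,

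$$\|\nabla^{j+1}w(t)\|_\infty+\|\nabla^ju(t)\|_\infty\le Ct^{-(j+1)/2}\|w(0)\|_\infty.$$

For the nonlinear solution, let $H$ be the supremum, over past times and $j\le2$, of $t^{(j+1)/2}$ times the left side. The $j$-th derivatives of the nonlinear terms are $O(H^2t^{-1-j/2})$. Duhamel's formula from $t/2$ gives $H\le C\sup|w|+CH^2$. For small data, $H$ is initially small by parabolic regularity. Hence $H=O(\delta_1)$ as long as $|w|\le\delta_1$, for a fixed small $\delta_1$.

During that time, for $t\ge1$, we have $u=O(\delta_1t^{-1/2})$ and

$$\psi_t=(1+bc)\nabla^2\psi+\mathbf a\cdot\nabla\psi+O(\delta_1t^{-3/2}),$$

with $\mathbf a$ bounded. The maximum principle gives

$$\|w(t)\|_\infty\le\|w(t_0)\|_\infty+C\delta_1t_0^{-1/2}\qquad(t\ge t_0\ge1).$$

Choose $t_0$ so that the last term is below $\delta_1/4$. Then choose $\delta_0$ so that $|w|\le\delta_1/4$ up to time $t_0$. The bound $\delta_1$ is never reached, and $A$ never vanishes. ∎

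### 5.2 The thermodynamic limit

A natural test for line L is to perturb the uniform oscillation weakly and at random, and to ask whether defects ever appear. By Theorem 2, the line defined by this test in the limit $L\to\infty$ is exactly BF. On the unstable side, the defect density is positive at every sufficiently late time.

This is compatible with the band seen in [1]. The construction uses many widely separated scales and gives no useful estimate of $T$ or $c_T$.

Two further questions remain open. We do not prove that the defects spread into sustained defect turbulence, since $c_T$ is not bounded below as $T\to\infty$. Nor do we exclude chaotic defect-free states reached from specially prepared data.

## 6. Conclusion

For every $b_1>b_3>0$, the two-dimensional CGL equation creates topological defects from arbitrarily small perturbations of its uniform oscillation, and does so with positive density when the perturbations are random. For such initial conditions, the defect-free band between BF and L is a finite-size effect, as Chaté and Manneville suspected. A natural next problem is to find how the size needed to observe defects diverges at the BF line.
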